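\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathcal Z}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\dd}{\mathfrak d}
\newcommand{\vep}{\varepsilon}
\newcommand{\un}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[White noise dispersion for supercritical NLS]
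{1D nonlinear Schr\"odinger equation with white noise dispersion:
global existence up to the septic power and blow-up below the scaling exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Schr\"odinger equation on the line with white noise dispersion and
nonlinearity $|u|^{2\sigma}u$. Debussche and Tsutsumi proved global well posedness for
$\sigma=2$, and it has been conjectured for all $\sigma<4$. We prove it in $H^1(\R)$ for
$2\le\sigma\le3$. We then disprove the conjecture: for every $\sigma$ close to $4$, there are
smooth initial data of arbitrarily small mass whose solutions blow up in arbitrarily short
time, with probability arbitrarily close to one.
\end{abstract}

\maketitle

\section{Introduction}

For the focusing nonlinear Schr\"odinger equation
$$
i\partial_tu+\partial_x^2u+|u|^{2\sigma}u=0,\qquad x\in\R,\ t>0,
$$
the threshold for the formation of singularities is given by scaling. All $H^1(\R)$ solutions
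are global when $\sigma<2$, and some of them blow up when $\sigma\ge2$ (see \cite{caz}). A
noise may change this picture in either direction. A random potential which is white in time
and smooth in space favors blow-up \cite{dBD05}, whereas a random dispersion works against it.

The second situation arises in optical fibers with dispersion management. In a diffusive limit
the coefficient of $\partial_x^2$ becomes a white noise \cite{marty}, \cite{dBD10}. For the
limit equation on $\R^d$, de Bouard and Debussche \cite{dBD10} obtained global solutions when
$\sigma<2/d$. Debussche and Tsutsumi \cite{DT} reached $\sigma=2$ for $d=1$, both in $L^2(\R)$
and in $H^1(\R)$. Their theorem has been extended to other irregular modulations by Chouk and
Gubinelli \cite{CG}, to the critical power in higher dimension by Duboscq and R\'eveillac
\cite{DR}, and to modulations with a continuous local time by Robert \cite{rob}, who also
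gives a local theory for higher powers. These global results rest on the conservation of the
mass, since the energy is not conserved, and they stop at $\sigma=2/d$.

The Brownian scaling preserves the $L^2$ norm when $\sigma=4/d$. On this basis, and on that of
one dimensional simulations, Belaouar, de Bouard and Debussche \cite{BBD} conjectured that the
critical power is $4/d$, so that solutions on the line should be global for all $\sigma<4$
(see also the introduction of \cite{rob}). This range was announced in an early arXiv version
of \cite{DR} but is not claimed in the published one. We know of no earlier proof of global
existence for large data, or of blow-up, for any $\sigma>2$.

In this article we first prove global existence for $\sigma\le3$. We add to the kinetic energy
a corrector, as in the perturbed test function method \cite{kush}, and control the remainder
by the bilinear virial identity of Planchon and Vega \cite{PV}. Under white noise dispersion
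the nonlinearity does not contribute to that identity.

We then show that the conjecture is false. A narrow pulse of small mass feels the nonlinearity
only while the Brownian motion is near the value at which the pulse is focused. With the local
time as a clock, it follows an averaged equation of the kind studied in \cite{GT} and
\cite{FGH}. For $\sigma=4$ this equation has Gaussian solitary waves, which are the maximizers
of a sharp inequality of Carneiro \cite{car}. The fluctuations of the local time make the
logarithm of the width of such a wave perform a random walk. (Random motions of soliton
parameters are studied formally, in another regime, in \cite{abp}.) We find that this walk
drifts towards zero width, fast enough to overcome the loss of mass by radiation. Most of the
work consists in controlling the radiation over infinitely many scales.

Several tools are borrowed. Hermite expansions of Strichartz functionals around the Gaussian
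appear in \cite{WZ}. Modulation of solitary waves goes back to \cite{wein}, and weighted
$L^\infty_xL^2_t$ estimates were used for their stability in \cite{miz}. Expansions at return
times of the Brownian motion are used for numerical purposes, in the periodic case, in
\cite{LV}. We also use an argument of Agmon \cite{agm} and Dudley's chaining \cite{dud}.

\section{Preliminaries and main results}

Let $\beta$ be a real Brownian motion on a stochastic basis $(\Omega,\F,\P,(\F_t)_{t\ge0})$.
For $\sigma\ge2$ we study the Stratonovich equation
\begin{equation}\label{nls}
\left\{
\begin{array}{l}
i\,du+\partial_x^2u\circ d\beta+|u|^{2\sigma}u\,dt=0,\quad x\in\R,\ t>0,\\
u(0)=u_0.
\end{array}
\right.
\end{equation}
A dilation of $x$ replaces $\partial_x^2$ by $\frac12\partial_x^2$, and we use this
normalization. Set
$$
U(a)=e^{ia\partial_x^2/2},\qquad F(z)=|z|^{2\sigma}z,\qquad Y_a(v)=iU(-a)F(U(a)v).
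$$
As in \cite{DT}, solutions are understood in the mild sense. This means that
$u(t)=U(\beta(t))v(t)$, where
\begin{equation}\label{ode}
\dot v=Y_{\beta(t)}(v),\qquad v(0)=u_0 .
\end{equation}
This is a locally Lipschitz differential equation in $H^1(\R)$. It has a unique maximal
solution, which is adapted and conserves the $L^2$ norm. If its lifetime $T^*(u_0)$ is finite,
then $\|u(t)\|_{H^1}\to\infty$ as $t\to T^*(u_0)$ and, by Gronwall's lemma,
$\|u(t)\|_{L^\infty}$ is unbounded.

\begin{Theorem}\label{t1}
Let $2\le\sigma\le3$ and let $u_0\in H^1(\R)$ a.s. be $\F_0$-measurable. Then \eqref{nls} has a
unique solution with paths a.s. in $C(\R^+;H^1(\R))$.
\end{Theorem}

\begin{Theorem}\label{t2}
There exists $\vep_0>0$ with the following property. If $|\sigma-4|<\vep_0$, there are an even
function $Q\in H^1(\R)$ and $\mu\in(0,\frac1{10})$ such that, for every $T>0$,
$$
\lim_{N\to\infty}\P\Big(T^*\big(\varphi+N^{\frac{1-\mu}2}Q(N\,\cdot)\big)\le T\Big)=1,
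$$
uniformly for even $\varphi$ in bounded subsets of $H^1(\R)$.
\end{Theorem}

\begin{Remark}
The function added to $\varphi$ has $L^2$ norm $N^{-\mu/2}\|Q\|_{L^2}$. Hence, for any
$T,\vep>0$, the even data in $C_0^\infty(\R)$ such that $\P(T^*\le T)\ge1-\vep$ are dense among
the even functions of $L^2(\R)$. Both theorems hold for the opposite sign of the nonlinearity,
as is seen by changing $(u,\beta)$ into $(\bar u,-\beta)$.
\end{Remark}

\begin{Remark}
The infimum of the powers for which blow-up can occur thus lies in $[3,4)$. We do not determine
it, and we do not compute $\vep_0$.
\end{Remark}

We write $\jb{f,g}=\int f\bar g\,dx$ and $(f,g)=\Re\jb{f,g}$. Differentials and operators are
real linear unless otherwise stated. For $p=(a,x)\in\R^2$ we set $\jb p=(1+|p|^2)^{1/2}$ and
$$
v[p]=(U(a)v)(x),\qquad \|v\|_*=\sup_p|v[p]|\le\|v\|_{L^2}^{1/2}\|v'\|_{L^2}^{1/2}.
$$
We also use the functionals
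$$
K(v)=\|v'\|_{L^2}^2,\qquad V(a,v)=\frac1{2\sigma+2}\int|U(a)v|^{2\sigma+2}dx,\qquad
S(v)=\int_\R V(a,v)\,da .
$$
The Strichartz estimate $\|U(\cdot)v\|_{L^4(\R;L^\infty)}\lesssim\|v\|_{L^2}$ (see \cite{caz})
gives
\begin{equation}\label{str}
\int_\R\|U(a)v\|_{L^\infty}^{2\sigma}da\lesssim\|v\|_{L^2}^4\|v\|_*^{2\sigma-4}.
\end{equation}

\section{Proof of Theorem \ref{t1}}

By conditioning we may take $u_0$ deterministic. In this section, constants depend on an upper
bound for $\|u_0\|_{L^2}$.

\begin{Lemma}\label{lK}
Let $\sigma\ge2$ and $\Psi(b,v)=\int_b^\infty V(a,v)\,da$. On $[0,T^*)$,
$$
d\big(K(v)+8\Psi(\beta,v)\big)=-8V(\beta,v)\,d\beta+r(t)\,dt,
$$
where $0\le\Psi\lesssim\|v\|_*^{2\sigma-4}$, $V(\beta,v)\lesssim\|u\|_{L^\infty}^{2\sigma}$ and
$|r|\lesssim\|v\|_*^{2\sigma-4}\|u\|_{L^\infty}^{2\sigma}$.
\end{Lemma}

\begin{proof}
With $f=U(a)v$ we have $\partial_aV=(F(f),\frac i2f'')$ and $K'(v)Y_a(v)=-2(f'',iF(f))$. Hence
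\begin{equation}\label{YK}
K'(v)Y_a(v)=4\partial_aV(a,v).
\end{equation}
By It\^o's formula,
$d\Psi=-V\,d\beta-\frac12\partial_aV\,dt+\partial_v\Psi\,Y_\beta(v)\,dt$. The identity follows
with $r=8\partial_v\Psi\,Y_\beta(v)$. Since
$|r|\le8\|F(u)\|_{L^2}\int\|F(U(a)v)\|_{L^2}da$, the bounds follow from \eqref{str}.
\end{proof}

\begin{Lemma}\label{lM}
Let $\tau\le T$ be a stopping time such that $\tau<T^*$ and $K(v)\le2R$ on $[0,\tau]$. Then
$$
\E\int_0^\tau\|u\|_{L^\infty}^6dt\lesssim(RT)^{1/2}.
$$
\end{Lemma}

\begin{proof}
For $\ell>0$ let $\phi(x)=-\ell e^{-|x|/\ell}$, so that
$\phi''=2\delta_0-\ell^{-1}e^{-|x|/\ell}$, and let
$$
\mathcal I(f)=\iint\phi(x-y)|f(x)|^2|f(y)|^2dx\,dy .
$$
For $f=U(a)v$ and $j=\Im\bar ff'$ we have $\partial_a|f|^2=-j'$ and
$\partial_aj=-(|f'|^2-\frac14(|f|^2)'')'$. Integrations by parts give the identity of
\cite{PV}, which extends to $H^1$ by density:
$$
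\partial_a^2\mathcal I(f)=\iint\phi''(x-y)\big|f'(x)\bar f(y)+f(x)\bar f'(y)\big|^2dx\,dy
\ge2\|(|f|^2)'\|_{L^2}^2-C\ell^{-1}K(v).
$$
As $\mathcal I$ depends only on $|f|$, we have $\mathcal I'(f)\,iF(f)=0$. It\^o's formula
therefore reads
$d\mathcal I(u)=\partial_a\mathcal I\,d\beta+\frac12\partial_a^2\mathcal I\,dt$, and
$\partial_a\mathcal I$ is bounded on $[0,\tau]$. Since $|\mathcal I|\lesssim\ell$,
$$
\E\int_0^\tau\|(|u|^2)'\|_{L^2}^2dt\lesssim\ell+RT/\ell .
$$
Take $\ell=(RT)^{1/2}$ and apply $\|h\|_{L^\infty}^3\lesssim\|h\|_{L^1}\|h'\|_{L^2}^2$ to
$h=|u|^2$.
\end{proof}

Let now $2\le\sigma\le3$, $T\le1$ and $K(u_0)=R\ge1$. Let $\tau$ be the minimum of $T$ and of
the first time when $K=2R$. On $[0,\tau]$ we have $\|v\|_*\lesssim R^{1/4}$, and Lemma
\ref{lM} gives $\E\int_0^\tau\|u\|_{L^\infty}^{2\sigma}dt\lesssim(RT)^{1/2}$. Thus
$$
\Psi\lesssim R^{1/2},\qquad\E\int_0^\tau|r|\,dt\lesssim RT^{1/2},\qquad
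\E\int_0^\tau V^2dt\lesssim R^2T^{1/2}.
$$
By Lemma \ref{lK} and Markov's inequality,
$\P(K(v(\tau))=2R)\le C(R^{-1/2}+T^{1/4})$. We fix $T$ so that this is at most $\frac12$ for
all large $R$.

We conclude by an iteration, as in \cite{dBD10}, \cite{DT}. For general $u_0$, let $\tau_j$ be
the first time when $K\ge2^j$. By the strong Markov property,
$\P(\tau_{j+1}\le\tau_j+T\,|\,\F_{\tau_j})\le\frac12$ on $\{\tau_j<\infty\}$ for large $j$. If
$T^*<\infty$, all the $\tau_j$ are finite and $\tau_{j+1}\le\tau_j+T$ from some index on. This
event has probability zero. \qed

\section{The averaged equation and its solitary wave}

From now on $|\sigma-4|\le0.01$ and all functions are even in $x$. Let
$\Sigma^j=H^j\cap\jb x^{-j}L^2$, let $\Sigma^{-1}$ be the dual of $\Sigma^1$, and let
$\mathsf h=\frac12(x^2-\partial_x^2)$. For $a=\tan\theta$, the lens transform
$$
(U(a)v)(x)=(\cos\theta)^{1/2}e^{\frac i2x^2\sin\theta\cos\theta}
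(e^{-i\theta\mathsf h}v)(x\cos\theta)
$$
shows that
\begin{equation}\label{lens}
|v[p]|\lesssim\jb p^{-1/2}\|v\|_{\Sigma^1},\qquad
Y_a(v)\,da=i(\cos\theta)^{\sigma-2}e^{i\theta\mathsf h}F(e^{-i\theta\mathsf h}v)\,d\theta .
\end{equation}
The averaged equation is $\dot v=Y(v)$, where $Y=\int_\R Y_a\,da=iS'$. It conserves the mass
and $S$.

Let $D_Nv=v(N\,\cdot)$. The maps $g=Ae^{i\alpha}U(-s)D_N$, with $A,N>0$ and $\alpha,s\in\R$,
form a group. Its Lie algebra $\mathfrak g$ is spanned by $1,i,x\partial_x,i\partial_x^2$. With
$m=A^2/N$ we have
\begin{equation}\label{sym}
Y_a(gv)=A^{2\sigma}gY_{N^2(a-s)}(v),\quad\|gv\|_{L^2}^2=m\|v\|_{L^2}^2,\quad
S(gv)=m^{\sigma+1}N^{\sigma-2}S(v),
\end{equation}
and $\|gv\|_*=A\|v\|_*$. We set $L_0=1-\frac12\partial_x^2$ and $\Gamma_0=iL_0\in\mathfrak g$.
If $S'(Q)=L_0Q$, then $e^{t\Gamma_0}Q=e^{it}U(-t)Q$ solves the averaged equation.

Consider first $\sigma=4$. Let $\phi_j$ be the normalized Hermite function of degree $2j$ with
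$\phi_j(0)>0$, and let $b_j=\big(4^{-j}\binom{2j}j\big)^{1/2}$. In this basis $-\partial_x^2$ is
tridiagonal, with entries $2j+\frac12$ at $(j,j)$ and $\sqrt{(j+1)(j+1/2)}$ at $(j,j+1)$. Put
$G_{jl}=\sqrt5\,b_jb_l\int e^{-4x^2}\phi_j\phi_l\,dx$. The generating function of the Laguerre
polynomials gives
\begin{equation}\label{gen}
\sum_{j,l}G_{jl}s^jt^l=\Big(1-\tfrac45(s+t)+\tfrac35st\Big)^{-1/2}
=\Big((1-\tfrac45s)(1-\tfrac45t)-\tfrac1{25}st\Big)^{-1/2}.
\end{equation}
In particular $G_{jl}>0$. Let $c_*=\frac5{2\pi}$ and $Q_4=(\sqrt5c_*)^{1/8}e^{-x^2/2}$. By
\eqref{lens},
\begin{equation}\label{YQ}
Y_a(Q_4)\,da=ic_*\|Q_4\|_{L^2}\sum_{j\ge0}f_j\cos^2\theta\,e^{2ij\theta}\phi_j\,d\theta,
\qquad f_j=(4/5)^jb_j .
\end{equation}
Integrating over $|\theta|<\pi/2$ we find $S'(Q_4)=L_0Q_4$.

We compute $S''(Q_4)$ in the same way. The entry $(j,l)$ of its conjugate linear part contains
the factor $\int\cos^2\theta\,e^{2i(j+l)\theta}d\theta$, so it vanishes if $j+l\ge2$. Its
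complex linear part is tridiagonal, with entries $\frac{25}4d_j/b_j^2$ and
$\frac{25}8e_j/(b_jb_{j+1})$, where $d_j=G_{jj}$ and $e_j=G_{j,j+1}$. Set
$$
c_j=\tfrac12(j+\tfrac12)b_j^2-\tfrac{25}8e_j,\qquad W_j=\tfrac{25}8(e_j+e_{j-1}-2d_j).
$$
Since $e_1=0.12$, we have $c_1=0$. Therefore $L_0-S''(Q_4)$ commutes with the orthogonal
projection $\Pi_4$ onto $\C\phi_0+\C\phi_1=\mathfrak gQ_4$. On the range of $P=1-\Pi_4$ it
equals $1+J$, where $J$ is complex linear and self-adjoint, and
\begin{equation}\label{form}
(J\psi,\psi)=\sum_{j\ge2}\big(c_j|\chi_{j+1}-\chi_j|^2+W_j|\chi_j|^2\big)
\qquad\text{for }\psi=\sum_{j\ge2}(-1)^jb_j\chi_j\phi_j .
\end{equation}

\begin{Lemma}\label{lJ}
We have $J\ge0$. The equation $J\psi=E\psi$, with $\Pi_4\psi=0$, has no nonzero solution in
$\Sigma^{-1}$ if $E=0$, and none in $H^1$ if $E>0$.
\end{Lemma}

\begin{proof}
Differentiating \eqref{gen} in $s$ we get
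$$
jG_{jl}=\tfrac45(j-\tfrac12)G_{j-1,l}+\tfrac45jG_{j,l-1}-\tfrac35(j-\tfrac12)G_{j-1,l-1}.
$$
We use this at $(j,j)$, and we eliminate $G_{j+1,j-1}$ between $(j+1,j)$ and $(j,j+1)$. With
$\Delta_j=d_j-e_j$ and $\Delta_j'=e_{j-1}-d_j$, the result is
$$
j\Delta_j'=0.6(j-\tfrac12)\Delta_{j-1}+0.1e_{j-1},\qquad
(j+1)\Delta_j=0.6(j-\tfrac12)\Delta_j'+0.3d_j .
$$
Thus the sequence $d_0,e_0,d_1,e_1,\dots$ decreases. Its first terms are exactly
$$
1,\ \ 0.4,\ \ 0.18,\ \ 0.12,\ \ 0.087,\ \ 0.0684,\ \ 0.05682,\ \ 0.048216,\ \ 0.0424935 .
$$
We claim that $j\Delta_j'\ge0.42e_{j-1}$ and $(j+1)\Delta_j\ge0.538d_j$ for $j\ge2$. The first
inequality holds for $j=2$. At rank $j$ it implies $(j-\frac12)\Delta_j'\ge0.398d_j$, hence the
second one. The second one implies $(j+\frac12)\Delta_j\ge0.538e_j$, hence the first one at
rank $j+1$.

It follows that $d_{j+1}\le(\frac{j+1}{j+2})^{0.95}d_j$, so that $d_j\le0.2(j+1)^{-0.95}$ for
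$j\ge4$. Moreover
$$
W_j=\frac{25}{8(j+1)}\big((0.4j+1.3)\Delta_j'-0.3d_j\big)
\ge-\frac{25d_j}{8(j+1)}\Big(0.132-\frac{0.546}j\Big).
$$
Hence $W_3\ge0$, and $W_j\ge-0.083\,l^{-1.95}(1-4/l)$ for $l=j+1\ge5$. We also have
$W_2=0.045$ and $c_2=0.255$. Wallis' inequality $b_j^2\ge(\pi(j+\frac12))^{-1/2}$ and
$e_j\le e_3$ give $c_j\ge0.2\sqrt{j+1/2}$ for $j\ge3$.

Let $\chi$ have finite support and let
$\mathcal D=W_2|\chi_2|^2+\sum c_j|\chi_{j+1}-\chi_j|^2$. By Schwarz's inequality,
$$
|\chi_j|^2\le\Big(W_2^{-1}+\sum_{2\le l<j}c_l^{-1}\Big)\mathcal D\le(9+10\sqrt j)\,\mathcal D .
$$
The function $l^{-1.95}(1-4/l)(9+10\sqrt l)$ is the sum of two unimodal functions on
$[4,\infty)$. Their integrals add up to less than $9.6$ and their maxima to less than $0.4$, so
its sum over the integers is less than $10$. We obtain $(J\psi,\psi)\ge0.17\,\mathcal D$. In
particular $J\ge0$.

Let $J\psi=E\psi$. We may take $\chi$ real. With $\pi_j=c_j(\chi_{j+1}-\chi_j)$ and $\pi_1=0$,
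the equation is $\pi_j-\pi_{j-1}=(W_j-Eb_j^2)\chi_j$. Suppose that $E=0$ and
$\psi\in\Sigma^{-1}$, that is $\sum j^{-3/2}\chi_j^2<\infty$. Let
$\varphi_j=\min(1,(2-j/R)_+)$. The lower bound applied to $\varphi\chi$ gives
$$
\chi_2^2\lesssim\sum c_j\chi_j\chi_{j+1}(\varphi_{j+1}-\varphi_j)^2
\lesssim\sum_{j\ge R-1}j^{-3/2}\chi_j^2\longrightarrow0\qquad(R\to\infty).
$$
So $\chi_2=0$, and then $\chi=0$.

Suppose that $E>0$. The sequence $h_j=1/c_j$ is decreasing and of order $j^{-1/2}$. With
$\omega=E/2\pi$, the sequence $Eb_j^2-W_j-\omega h_j$ is absolutely summable, by Stirling's
formula and the bounds above. For constant $h$, the recursion $\tilde\pi=\pi-\omega h\chi$,
$\tilde\chi=\chi+h\tilde\pi$ preserves $\pi^2+\omega\chi^2-\omega h\pi\chi$. Therefore
$\mathcal E_j=\pi_{j-1}^2+\omega\chi_j^2-\omega h_j\pi_{j-1}\chi_j$, which is positive definite
for large $j$, satisfies $|\mathcal E_{j+1}-\mathcal E_j|\le\epsilon_j\mathcal E_j$ with
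$\sum\epsilon_j<\infty$. If $\chi\ne0$, it has a positive limit. But $\psi\in H^1$ implies
$\sum(b_j^2\chi_j^2+h_j\pi_j^2)<\infty$, hence $\sum h_j\mathcal E_j<\infty$. So $\chi=0$.
\end{proof}

\begin{Proposition}\label{pQ}
For $\sigma$ close to $4$ there is a real solution $Q$ of $S'(Q)=L_0Q$, equal to $Q_4$ for
$\sigma=4$, such that $Q$ and $Q''$ are continuous functions of $\sigma$ with values in
$\Sigma^6$. In particular $g\mapsto gQ$ is $C^3$ with values in $\Sigma^2$.
\end{Proposition}

\begin{proof}
Since $F$ is $C^8$, \eqref{lens} shows that $v\mapsto v-L_0^{-1}S'(v)$ is $C^1$ on $\Sigma^6$,
jointly continuous in $(\sigma,v)$ together with its differential. It preserves real
functions. The operator $S''(Q_4)$ is compact on $\Sigma^6$, since its matrix is tridiagonal
with entries tending to zero. By the implicit function theorem, it remains to see that
$L_0-S''(Q_4)$ is injective on real functions. On the range of $P$ this follows from $J\ge0$.
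On the range of $\Pi_4$, \eqref{sym} shows that it maps $Q_4$ and $xQ_4'$ to the independent
functions $-8L_0Q_4$ and $2(Q_4-Q_4'')$.
\end{proof}

We now introduce a local norm. Let $\kappa=3.9$ and let $\X$ be the completion of $L^2$ for
$$
\|w\|_\X^2=\int_{\R^2}\jb p^{-\kappa}|w[p]|^2dp\lesssim\|w\|_*^2 .
$$
Its dual $\X^*$ consists of the functions $\T f=\int U(-a)f(a,\cdot)\,da$ with
$f\in L^2(\jb p^\kappa dp)$, and carries the quotient norm. We have
$\Sigma^2\subset\X^*\subset L^2\subset\X$. For the first inclusion, write
$v=\T(\un_{[0,1]}(a)v[p])$. The group acts on $\X$ and $\X^*$ with locally uniform bounds.

Let $\mathfrak A$ be the Banach algebra of operators $B:\X\to\X^*$ such that
$g\mapsto gBg^{-1}$ is $C^2$, in operator norm, on a fixed compact neighborhood of the
identity. We have $Y'(gQ)w=i\T\big(F'(gQ[p])w[p]\big)$. The multiplier and its first two
derivatives in $g$ are $O(\jb p^{-\sigma})$, and $\sigma>\kappa$. Hence $Y'(Q)\in\mathfrak A$,
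continuously in $\sigma$.

Let $\LL=Y'(Q)-\Gamma_0$. Let $\Pi\in\mathfrak A$ be the projection onto $\mathfrak gQ$ along
$$
\Z=\{w\in\X:\ (w,i\Gamma Q)=0\text{ for all }\Gamma\in\mathfrak g\}.
$$
It equals $\Pi_4$ for $\sigma=4$, so it is well defined for $\sigma$ close to $4$.
Differentiating $Y(gQ)=A^{2\sigma}N^{-2}g\Gamma_0Q$ shows that $\LL$ preserves $\mathfrak gQ$.
As $i\LL$ is symmetric, $\LL$ also maps $\Z\cap H^2$ into $\Z$.

To damp the directions $\mathfrak gQ$, define $\lambda_4:\X\to\mathfrak g$ by
$\lambda_4(w)Q_4=(\LL|_{\sigma=4}+1+i)\Pi_4w$, and set $\lambda=\lambda_4\Pi$. Define
$\W\in\mathfrak A$ by
$$
i\W w=Y'(Q)w-\lambda(w)Q .
$$
Its value $\V_4$ at $\sigma=4$ is complex linear, and
\begin{equation}\label{H4}
-\tfrac12\partial_x^2-\V_4=JP-i\Pi_4 .
\end{equation}
For other $\sigma$, a transformation of Bogoliubov type restores complex linearity.

\begin{Lemma}\label{lB}
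For $\sigma$ close to $4$ there are $B,\V\in\mathfrak A$, with $\V$ complex linear and
$BH^2\subset H^2$, such that $B\to0$ and $\V\to\V_4$ as $\sigma\to4$, and
\begin{equation}\label{bog}
(1+B)(\Gamma_0-i\W)=(\Gamma_0-i\V)(1+B).
\end{equation}
\end{Lemma}

\begin{proof}
Let $\W_1$ and $\W_2$ be the complex linear and conjugate linear parts of $\W-\V_4$, and let
$L_*=L_0-\V_4$. For conjugate linear $B$, \eqref{bog} holds with $\V=\V_4+\W_1-B\W_2$ as soon as
\begin{equation}\label{ric}
L_*B+BL_*=\W_1B+B\W_1-\W_2-B\W_2B .
\end{equation}
The operator $ge^{-tL_0}g^{-1}$ is $e^{-t}$ times a Gaussian convolution. Together with two
derivatives in $g$, it is $O(\jb t^Ce^{-t})$ on $\X$ and on $\X^*$. By \eqref{H4},
$\|e^{-tL_*}\|_{L^2\to L^2}\le e^{-t}$. Duhamel's formula and the inclusions
$\X^*\subset L^2\subset\X$ then give a bound $O(\jb t^Ce^{-t})$ for $ge^{-tL_*}g^{-1}$ on $\X$
and $\X^*$. Differentiating that formula gives such a bound for two derivatives in $g$. Thus
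$C\mapsto\int_0^\infty e^{-tL_*}Ce^{-tL_*}dt$ is bounded on $\mathfrak A$, and it solves
$L_*B+BL_*=C$. Since $\W_1,\W_2\to0$, we can solve \eqref{ric} by contraction.
\end{proof}

\section{The linearized equation and smoothing type estimates}

Let $H=-\frac12\partial_x^2-\V$. For $p=(a,x)$ we write $\rho=\rho(p)=1+|x|+|a|^{1/2}$, and
$\rho'=\rho(p')$. Note that
\begin{equation}\label{int}
\int\rho^{1.84}\jb p^{-\kappa}dp<\infty .
\end{equation}

\begin{Proposition}\label{pR}
For $\sigma$ close to $4$ and $\Im E>0$ we have
$((H-E)^{-1}\T f)[p]=\int R(E;p,p')f(p')\,dp'$, with a kernel which is analytic in $E$,
continuous up to the real axis, and bounded by $C(\rho\rho')^{0.92}$. For real $E,E'$,
$$
|R(E;p,p')-R(E';p,p')|\lesssim|E-E'|^{0.42}(\rho\rho')^{0.92}.
$$
\end{Proposition}

\begin{proof}
\emph{Step 1: the free kernel.} Let $k=\sqrt{2E}$ with $\Im k\ge0$, and
$\K(t,x)=(2\pi it)^{-1/2}e^{ix^2/2t}$. The free kernel is $R_0(p-p')$, where
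$$
R_0(p)=i\int_0^\infty e^{iEt}\K(t+a,x)\,dt=\frac ik\,\mathsf e(p),\qquad
\mathsf e(p)=\big(U(a)e^{ik|\cdot|}\big)(x).
$$
Since Fresnel integrals are bounded, $U(a)(\un_{x>0}e^{ikx})$ is bounded uniformly in $a$ and
$k$. So $\mathsf e$ and $\partial_xR_0$ are bounded. With $\partial_aR_0=-iER_0-i\K$ we deduce
\begin{equation}\label{lip}
|R_0|\lesssim|k|^{-1},\qquad|R_0(p)-R_0(p')|\lesssim|x-x'|+|a-a'|^{1/2}.
\end{equation}
Denote by $[\,\cdot\,]$ the $C^{1/2}$ seminorm in $E\in\R$. For real $E$,
$$
\mathsf e(p)=e^{-iEa}\Big(e^{ik|x|}-k\int_0^ae^{iEt}\K(t,x)\,dt\Big).
$$
In particular the last term is bounded uniformly in $a$. By an integration by parts, its
increment between $E$ and $E'$ is $O(|a||E-E'|+|a|^{1/2}|k-k'|)$. Hence
$[\mathsf e(p)]\lesssim\rho$.

Let $\mathsf d(p)=R_0(p)-R_0(0)$ and
$\mathsf q=\mathsf d(p-p')-\mathsf d(p)-\mathsf d(-p')$. By symmetry we assume $\rho'\le\rho$.
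Then $|\mathsf q|\lesssim\rho'$ by \eqref{lip}. Moreover
$\mathsf q=\int_0^\infty e^{iEt}\mathsf k(t)dt$, where $\mathsf k$ is a second difference of
$i\K$, and $|\mathsf k(t)|\lesssim\rho\rho't^{-3/2}$ for $t\ge4\rho^2$. The integral over
$t\ge4\rho^2$ is $O(\rho')$ and has seminorm $O(\rho\rho')$. The rest is therefore $O(\rho')$,
and by Bernstein's inequality its derivative in $E$ is $O(\rho^2\rho')$. So
$[\mathsf q]\lesssim\rho\rho'$. The same argument gives $[\mathsf d(-p')]\lesssim\rho'^2$.

\emph{Step 2: a reference operator without resonance.} The resolvent of
$-\frac12\partial_x^2+\delta_0$ has the kernel
$$
R_1=R_0(p-p')-\frac{R_0(p)R_0(-p')}{1+R_0(0)}
=\mathsf q-(\mathsf e(p)-1)\mathsf d(-p')+\frac i{k+i}\,\mathsf e(p)\mathsf e(-p').
$$
By Step 1, $|R_1|\lesssim\min((\rho\rho')^{1/2},|k|^{-1})$ and $[R_1]\lesssim\rho\rho'$. By
interpolation, $R_1$ satisfies the estimates of the proposition. By \eqref{int}, it is a
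Hilbert--Schmidt operator from $\X^*\oplus\C\delta_0$ to $\X\oplus\C$, where the second
component is the value at $p=0$. This operator is continuous on $\Im E\ge0$, H\"older
continuous of order $0.42$ on $\R$, and tends to zero at infinity. With
$\tilde\V(\psi,c)=\V\psi+c\delta_0$ we have
$$
R=R_1+R_1\tilde\V(1-R_1\tilde\V)^{-1}R_1 .
$$
So it suffices to bound $(1-R_1\tilde\V)^{-1}$ uniformly on $\Im E\ge0$. By perturbation we may
take $\sigma=4$. By the Fredholm alternative we only have to prove injectivity.

\emph{Step 3: injectivity.} Let $\psi=R_1(f+\psi(0)\delta_0)$ with $f=\V_4\psi$. If $E\ne0$,
this means that $\psi=R_0f$. For $E\notin[0,\infty)$ we get $\psi\in H^2$, and $\psi=0$ by
\eqref{H4} and $J\ge0$.

For $E>0$ we argue as in \cite{agm}. Since $\V_4-i\Pi_4$ is symmetric,
$$
c|\hat f(k)|^2=\Im\jb{R_0f,f}=\Im\jb{\psi,\V_4\psi}=-\|\Pi_4\psi\|_{L^2}^2
$$
with $c>0$. So $\hat f(\pm k)=0$ and $\Pi_4\psi=0$. As $f\in\T L^1(\jb p^{0.9}dp)$, the function
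$\hat f$ is locally H\"older continuous of order $0.9$. Hence $\psi\in H^2$, and $\psi=0$ by
Lemma \ref{lJ}.

For $E=0$, the bound $|R_1|\lesssim\min(\rho,\rho')\le\rho^{0.08}\rho'^{\,0.92}$ gives
$|\psi(x)|\lesssim\jb x^{0.08}$, so that $\psi\in\Sigma^{-1}$. Passing to the limit from
$\Im E>0$ gives $-\frac12\psi''=f$. Testing against the $\phi_j$ and using \eqref{H4}, we get
$\Pi_4\psi=0$ and $J\psi=0$. Lemma \ref{lJ} applies again.
\end{proof}

We now let the scale vary. For $n>0$ set
$$
\V_n=n^2D_n\V D_n^{-1},\qquad\|y\|_{\X_n}=\|D_n^{-1}y\|_\X,\qquad
\|f\|_{\X_n^*}=n^{-2}\|D_n^{-1}f\|_{\X^*}.
$$
Then $\|\V_ny\|_{\X_n^*}\lesssim\|y\|_{\X_n}$ and
$|\jb{f,y}|\le n\|f\|_{\X_n^*}\|y\|_{\X_n}$. Let $\nu\in(0,1)$, $\delta>0$ and $n_*>1$. A
continuous function $n:[0,\bar s]\to[n_*,\infty)$ is called \emph{admissible} if, for
$s\le s'$,
\begin{gather}
n(s')\ge n(s)^{1-\delta},\qquad s'-s\le n(s)^{\nu-2+\delta},\label{a1}\\
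|\log n(s')-\log n(s)|^2\le n(s)^{2-\nu+\delta}(s'-s)\quad
\text{whenever the right side is at most }1.\label{a2}
\end{gather}
The distance between two such functions is $\sup|\log(n/n')|$. We denote by $y_n^f$ the solution
of
\begin{equation}\label{lin}
\partial_sy=\tfrac i2\partial_x^2y+i\V_{n(s)}y+f,\qquad y(0)=0,
\end{equation}
and we set $\|f\|_n^2=\int_0^{\bar s}n^{8/5}\|f\|_{\X_n^*}^2ds$.

\begin{Proposition}\label{pS}
Let $\delta$ be small, depending on $\nu$, and then let $n_*$ be large. For admissible $n$,
\begin{equation}\label{smo}
\int_0^{\bar s}n^{8/5}\|y_n^f\|_{\X_n}^2ds\lesssim\|f\|_n^2 .
\end{equation}
Fix $C_0\ge2$ and let $\M=\exp(\frac12\bar N^{-C_0}\partial_x^2)$. If $n,n'\le\bar N$ are
admissible and at distance $r\le4$, then
\begin{equation}\label{sup}
\|\M y_n^f(\bar s)\|_*+r^{-1}\|\M(y_n^f-y_{n'}^f)(\bar s)\|_*
\lesssim\bar N^{1/5}\log\bar N\,\|f\|_n .
\end{equation}
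\end{Proposition}

\begin{proof}
Suppose first that $n\equiv1$ and $f=\T\tilde f$. Then $y(\cdot)[p]$ is the integral in $p'$ of
causal Fourier multipliers in $s$, with symbols $-iR(E;p,p')$, applied to
$\tilde f(\cdot,p')$. By Proposition \ref{pR} their norms on $L^2(ds)$ are
$O((\rho\rho')^{0.92})$. Between two intervals at distance $d$ we gain a factor $d^{-0.42}$.
Indeed, we may subtract from the symbol its convolution with an approximate identity whose
Fourier transform is supported in $(-d,d)$.

Let $\rho_n(p)=\rho(n^2a,nx)$. By \eqref{int}, the norm
$\sup_p\rho_n(p)^{-0.92}\|y(\cdot)[p]\|_{L^2(I)}$ dominates that of $L^2(I;\X_n)$. By scaling and
\eqref{int}, any $f\in\X_{n'}^*$ can be written $\T\tilde f$ with
$\int\rho_{n'}^{0.92}|\tilde f|\,dp\lesssim n'\|f\|_{\X_{n'}^*}$. The same holds for functions
of $s$, with $L^2(ds)$ norms inside the integral and on the right. The kernel at scale $n$
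carries a factor $1/n$, and $\rho_n\le\max(1,n/n')\rho_{n'}$. So, for constants $n,n'$ and $f$
supported in an interval $I'$,
\begin{equation}\label{fro}
\sup_p\rho_n(p)^{-0.92}\|y_n^f(\cdot)[p]\|_{L^2(I)}\lesssim
\frac{\max(1,n'/n)}{\jb{n^2\operatorname{dist}(I,I')}^{0.42}}\,\|f\|_{L^2(I';\X_{n'}^*)} .
\end{equation}

Now let $n$ be admissible and $y=y_n^f$. Cut $[0,\bar s]$ into consecutive intervals $I_j$ of
length $n_j^{\nu-2-2\delta}$, where $n_j$ is the value of $n$ at the left end of $I_j$. The last
one may be shorter. By \eqref{a2}, $\log n$ varies by at most $n_*^{-\delta/2}$ on $I_j$. By
\eqref{a1}, at most $C2^{3\delta l}$ of the $n_j$ lie in $[2^l,2^{l+1}]$. Put
$$
X_j=n_j^{4/5}\sup_p\rho_{n_j}(p)^{-0.92}\|y(\cdot)[p]\|_{L^2(I_j)},\qquad
F_j=\|f\un_{I_j}\|_n .
$$
The $X_j$ are finite by the Strichartz estimate. To bound $X_j$, we view $y$ as a solution for
the constant scale $n_j$, with the source $(f+i\V_ny)-i\V_{n_j}y$. On each $I_l$, $l\le j$, we
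apply \eqref{fro} with $n'=n_l$ to the first term and with $n'=n_j$ to the second one. On
$I_{j-1}\cup I_j$ we use instead that $\V_n-\V_{n_j}$ is small. As $n_l/n_j\le n_l^\delta$, we
get
$$
X_j\lesssim F_j+F_{j-1}+n_*^{-\delta/2}(X_j+X_{j-1})+\sum_{l\le j-2}M_{jl}(F_l+X_l),
$$
where
$$
M_{jl}=n_l^\delta(n_j/n_l)^{4/5}\big(n_j^2n_l^{\nu-2-2\delta}\big)^{-0.42}
\le(n_l/n_j)^{0.04}\,n_l^{2\delta-0.42\nu}\le(n_jn_l)^{-0.04\nu}.
$$
For small $\delta$, the Hilbert--Schmidt norm of $(M_{jl})$ tends to zero as $n_*\to\infty$.
Hence $\sum X_j^2\lesssim\sum F_j^2$, which gives \eqref{smo}.

Let $\vartheta=\bar N^{-C_0}$. By Duhamel's formula for the free group,
$$
(\M y(\bar s))[p]=\int_0^{\bar s}\jb{f+i\V_ny,\psi(s)}\,ds,
$$
where $\psi(s)$ is the even part of $U(s-\bar s-a)\M\delta_x$. Since
$\|U(t)\M\delta_x\|_{L^\infty}^2\lesssim(|t|+\vartheta)^{-1}$,
\begin{equation}\label{psi}
\|\psi(s)\|_{\X_n}^2\lesssim\int_\R\frac{n^2\jb{n^2a'}^{1-\kappa}}
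{|a'+s-\bar s-a|+\vartheta}\,da' .
\end{equation}
We have $\bar s\le1$, and $n$ takes values in $O(\log\bar N)$ dyadic intervals. So
$\int\|\psi\|_{\X_n}^2ds\lesssim\log^2\bar N$. Schwarz's inequality and \eqref{smo} give the
bound on the first term of \eqref{sup}. Finally, $y_n^f-y_{n'}^f$ solves \eqref{lin} with the
source $i(\V_n-\V_{n'})y_{n'}^f$, whose norm is $O(r\|f\|_n)$ by \eqref{smo}.
\end{proof}

\section{The drift of the mass and of the scale}

By the implicit function theorem, any $v$ close to $Q$ in $\X$ can be written $v=g(Q+w)$, with
$w\in\Z$ and $g$ a $C^2$ function of $v$ close to the identity. Let $m,N$ be the parameters of
$g$. Let $\mathcal J=(1+B)^{-1}i(1+B)$, so that $\mathcal J-i\in\mathfrak A$. We define
\begin{gather*}
\Phi_m(v)=\log m-\frac{(iw,(\mathcal J-i)w)}{\|Q\|_{L^2}^2},\qquad
\Phi_S(v)=\log(m^{\sigma+1}N^{\sigma-2})+\frac{(S''(Q)w,w)}{2S(Q)},\\
\Phi_N=\frac{\Phi_S-(\sigma+1)\Phi_m}{\sigma-2}=\log N+O(\|w\|_\X^2).
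\end{gather*}
Let $\Phi$ be any of these functionals. It is $C^2$ near $Q$ in $\X$, because
$(Cw,w)=m^{-1}(gCg^{-1}(v-gQ),v-gQ)$ for $C\in\mathfrak A$. Moreover
$\Phi(gv)=\Phi(v)+\Phi(gQ)$ for $g$ close to the identity. For a vector field $Z$ we write
$Z\Phi(v)=\Phi'(v)Z(v)$.

Let $Y^{(2)}(w)=Y(Q)+Y'(Q)w+\frac12Y''(Q)(w,w)$. By \eqref{lens}, this polynomial is continuous
from the norm $\|\cdot\|_*$ to $\X^*$.

\begin{Lemma}\label{lP}
If $w\in\Z\cap H^1$ and $\|w\|_*$ is small, then $\Phi'(Q+w)Y^{(2)}(w)=O(\|w\|_*^3)$. In
particular $Y\Phi(v)=O(\|v-Q\|_{H^1}^3)$.
\end{Lemma}

\begin{proof}
At $Q+w$ with $w\in\Z$, the differential of $g$ solves a $4\times4$ linear system whose
coefficients are affine in $w\in\X$. So $\Phi'(Q+w)Y^{(2)}(w)$ is analytic in $w$ for the norm
$\|\cdot\|_*$. We have to show that its terms of degree at most two vanish. By density it is
enough to prove that $Y\Phi(Q+w)=O(t^3)$ for $w=t\tilde w$, with $\tilde w\in\Z\cap\Sigma^6$
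fixed.

Denote derivatives along $Y$ by a dot. We have $Y(Q+w)-\Gamma_0(Q+w)=\LL w+O(t^2)$ and
$\LL w\in\Z$. Hence $\dot g=\Gamma_0+O(t^2)$, and $\dot w=\LL w+O(t^2)$ in $H^1$. On $\Z$ we have
$(Q,w)=(S'(Q),w)=0$. The conservation of $S$ and of the mass, with \eqref{sym}, then shows that
$\Phi_S$ and $\log m+\|w\|_{L^2}^2/\|Q\|_{L^2}^2$ have derivatives $O(t^3)$.

It remains to treat $(iw,\mathcal Jw)$. By \eqref{bog}, $\mathcal J$ commutes with
$\LL-\lambda(\cdot)Q$. Since $\lambda(w)=0$ and $iw$ is orthogonal to $\mathfrak gQ$,
$$
(iw,\mathcal J\LL w)=(iw,\LL\mathcal Jw)=-(i\LL w,\mathcal Jw).
$$
So the derivative of $(iw,\mathcal Jw)$ is $O(t^3)$ as well. The last assertion follows from
\eqref{str} and \eqref{sym}.
\end{proof}

We shall see that the drift of $\Phi$ is
\begin{equation}\label{dPhi}
\dd(\Phi)=2\int_{-\infty}^0Y_a\Phi(Q)\,da+\iint_{\R^2}
\Big(\frac12+2\min(|a|,|b|)\un_{ab>0}\Big)Y_aY_b\Phi(Q)\,da\,db .
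\end{equation}
The integrals converge absolutely by \eqref{lens}, and they are continuous in $\sigma$. We write
$\dd_m=\dd(\Phi_m)$ and $\dd_N=\dd(\Phi_N)$. The next computation is the cause of the blow-up.

\begin{Proposition}\label{pD}
For $\sigma$ close to $4$, we have $\dd_N>0$ and $\mu:=-\dd_m/\dd_N\in(0,\frac1{10})$.
\end{Proposition}

\begin{proof}
By continuity we may take $\sigma=4$. All functions of $v$ are evaluated at $Q=Q_4$. Let
$Z_c=\int_c^\infty Y_a\,da$. By Lemma \ref{lP}, $Y^2\Phi=Z_cY\Phi=0$. Since $\Phi$ is invariant
under $e^{t\Gamma_0}$, \eqref{sym} gives $YY_b\Phi=-\partial_bY_b\Phi$, hence
$YZ_c\Phi=Y_c\Phi$. The double integral in \eqref{dPhi} is
$$
2\int_0^\infty Z_c^2\Phi\,dc+2\int_{-\infty}^0(Y-Z_c)^2\Phi\,dc,
$$
and $(Y-Z_c)^2\Phi=Z_c^2\Phi-Y_c\Phi$. Therefore $\dd(\Phi)=2\int_\R Z_c^2\Phi\,dc$.

Here $B=0$ and $K(Q)=\frac12\|Q\|_{L^2}^2$. Also
$\|v\|_{L^2}^2=m(\|Q\|_{L^2}^2+\|w\|_{L^2}^2)$ and $K(v)=mN^2(K(Q)+K(w))$. The field $Z_c$
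conserves the mass, the derivative of $w$ along it is $PZ_c$, and $S''\ge0$ by convexity. With
$\psi_c=PZ_c/\|Q\|_{L^2}$ we obtain
\begin{equation}\label{Z2}
Z_c^2\Phi_m=-2\|\psi_c\|_{L^2}^2,\qquad
2Z_c^2\Phi_N\ge Z_c^2\log K-4K(\psi_c)+2\|\psi_c\|_{L^2}^2 .
\end{equation}
By \eqref{YQ}, for $c=\tan\theta$,
$$
Z_c=ic_*\|Q\|_{L^2}\sum_{j\ge0}f_j\omega_j(\theta)\phi_j,\qquad
\omega_j(\theta)=\int_\theta^{\pi/2}\cos^2t\,e^{2ijt}dt .
$$
Let $z=-e^{2i\theta}$ and $j\ge2$. Up to a factor of modulus one independent of $j$,
$\omega_j/\cos\theta$ equals
$$
\frac{(-1)^j}4\Big(\frac2{j(j^2-1)}\sum_{l=0}^{j-2}z^l-\frac{j+2}{j(j+1)}z^{j-1}
+\frac{z^j}{j+1}\Big).
$$
Parseval's identity gives $\int|\omega_j|^2dc=\frac\pi{8(j^2-1)}$ and
$\int\omega_j\bar\omega_{j+1}dc=\frac\pi{16j(j+1)}$. Hence
\begin{gather}
\int\|\psi_c\|_{L^2}^2dc=\frac{\pi c_*^2}8\,\Theta,\qquad
\Theta=\sum_{j\ge2}\frac{f_j^2}{j^2-1},\label{i1}\\
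\int\big(4K(\psi_c)-2\|\psi_c\|_{L^2}^2\big)dc=\pi c_*^2\sum_{j\ge2}f_j^2
\Big(\frac j{j^2-1}+\frac{2j+1}{5j(j+1)}\Big).\label{i2}
\end{gather}

By \eqref{YK}, $Z_cK=-4V(c,\cdot)$. At $Q$ this gives $Z_cK/K=-\frac45c_*\cos^4\theta$, so
$\int(Z_cK/K)^2dc=\pi c_*^2/5$. It also gives $Z_c^2K=4(iY_c,Z_c)$, so
$$
\int\frac{Z_c^2K}K\,dc=8c_*^2\sum_{j\ge1}f_j^2
\iint_{-\frac\pi2<\theta<t<\frac\pi2}\cos^2\theta\cos^2t\,\sin(2j(t-\theta))\,d\theta\,dt .
$$
The last integral equals $\frac{15\pi}{64}$ for $j=1$, and
$\frac\pi{32}(\frac1{j-1}+\frac4j+\frac1{j+1})$ for $j\ge2$. Since $f_1^2=\frac8{25}$,
\begin{equation}\label{i3}
\int Z_c^2\log K\,dc=\pi c_*^2\Big(\frac25+\sum_{j\ge2}f_j^2
\Big(\frac j{2(j^2-1)}+\frac1j\Big)\Big).
\end{equation}
From \eqref{Z2}--\eqref{i3} we get $\dd_m=-\frac\pi2c_*^2\Theta<0$ and
$$
\dd_N\ge\pi c_*^2\Big(\frac25+\sum_{j\ge2}f_j^2
\Big(\frac1j-\frac j{2(j^2-1)}-\frac{2j+1}{5j(j+1)}\Big)\Big)\ge\frac{2\pi}5c_*^2 .
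$$
Indeed, the coefficient of $f_j^2$ vanishes for $j=2$ and is at least
$\frac3{5j}-\frac j{2(j^2-1)}>0$ for $j\ge3$. Finally $\sum_{j\ge0}f_j^2=\frac53$ and
$f_2^2=0.1536$. So $\Theta\le0.0512+\frac18(\frac53-1.4736)<0.076$, and
$\mu\le\frac54\Theta<0.095$.
\end{proof}

We next describe one step of the evolution. Let $0<\vep<10^{-3}$, let $\gamma>0$ be small, and
let $\eta=\gamma^{0.49}$. Consider
\begin{equation}\label{step}
\dot v=\gamma Y_{\beta(t)}(v),\quad v(0)=Q+w\in H^1,\qquad\|w\|_*\le\eta,\quad
\|v(0)\|_{L^2}^2\le\gamma^{-0.26}.
\end{equation}
Let $h=\gamma(1+O(\eta))$ be given. We run $\beta$ until its local time (occupation density) at
$0$ equals $1$, and then until it hits $h$. Call $\bar t$ the final time and $L(a)$ the local
time at $a$ up to $\bar t$. Set
\begin{gather*}
\Xi=\sup_a\frac{L(a)}{\jb a},\qquad\Lambda=1+\max_{[0,\bar t]}|\beta|,\qquad
\G=\{\Xi\le\gamma^{-\vep},\ \Lambda\le\gamma^{-2.02}\},\\
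q(w)=\|w\|_\X^2+\big\|\jb p^{(\kappa+1)/2-\sigma}|w[p]|^2\big\|_{L^2(\jb p\le\eta^{-2})} .
\end{gather*}

\begin{Proposition}\label{pstep}
We have $\P(\G^c)\lesssim\gamma^{2.02}$, $\E(\bar t\un_\G)\lesssim\gamma^{-3}$ and
$\E\,\Xi^2\lesssim1$. On $\G$ the solution exists on $[0,\bar t]$, satisfies
$\|v(t)-v(0)\|_*\lesssim\gamma\Xi$, and
\begin{equation}\label{inc}
v(\bar t)-v(0)=\gamma\big(Y(Q)+Y'(Q)w+\xi+e\big)+\zeta .
\end{equation}
Here $\xi$ is a centered random variable, and
$$
\|\xi\|_{\X^*}\lesssim\gamma^{-\vep},\qquad\|e\|_{\X^*}\lesssim\gamma^{1-2\vep}+q(w),\qquad
\E(\|\zeta\|_*\un_\G)\lesssim\gamma^{3.1}.
$$
Moreover, as $\gamma\to0$, uniformly in $w$ and $h$,
\begin{equation}\label{drift}
\E\big(\un_\G(\Phi(v(\bar t))-\Phi(v(0)))\big)=\gamma^2(\dd(\Phi)+o(1)).
\end{equation}
\end{Proposition}

\begin{proof}
\emph{Step 1: local times.} We use the Ray--Knight theorem \cite[Ch.~XI]{RY}: when the local
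time at $0$ reaches $1$, the local times on each half line form a squared Bessel process
$\ell_a$ of dimension $0$ started from $1$. Thus $\E\ell_a=1$ and
$\E e^{\ell_R/4R}=e^{1/2R}$. Doob's inequality gives
$\P(\sup_{[0,R]}\ell\ge xR)\lesssim R^{-1}e^{-x/4}$ for $R,x\ge1$, and this can be summed over
dyadic $R$. The additional local time spent at $0$ before hitting $h$ is exponential with mean
$2h$. Cutting it into unit pieces, we see that all moments of $\Xi$ are bounded for $h\le1$. The
gambler's ruin estimate gives $\P(\Lambda>x)\lesssim1/x$, and $\bar t\lesssim\Xi\Lambda^2$. The
first three bounds follow.

The Green functions of the Brownian motion killed at $h$, and at $0$, give
\begin{gather}
\E L(a)=1+2(h-a_+)_+,\label{m1}\\
\lim_{h\to0}\E\iint_{0<t<t'<\bar t}\phi(\beta(t),\beta(t'))\,dt\,dt'
=\iint\Big(\frac12+2\min(|a|,|b|)\un_{ab>0}\Big)\phi(a,b)\,da\,db\label{m2}
\end{gather}
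for $|\phi|\lesssim\jb a^{-3}\jb b^{-3}$. In \eqref{m2} the term $\frac12$ comes from pairs of
distinct excursions and the other term from single excursions. The wait for $h$ disappears in
the limit by dominated convergence.

\emph{Step 2: the expansion.} Let $Y_a^\flat$ be defined as $Y_a$, with $F$ multiplied by the
indicator of the near region $\{\jb p\le\eta^{-2}\}$. Write
$$
v(t)=v(0)+\gamma\int_0^tY_\beta^\flat(v)\,dt'+\zeta(t),\qquad\zeta=\zeta(\bar t).
$$
As long as $\|v-Q\|_*\le2\eta$, we have $|v[p]|\lesssim\jb p^{-1/2}$ in the near region and
$|v[p]|\lesssim\eta$ outside. We use the occupation formula and the dispersive estimate
$$
\|\T f\|_*\lesssim\sup_b\int|a-b|^{-1/2}\|f(a,\cdot)\|_{L^1}da .
$$
They show that the near term is $O(\gamma\Xi)$ in $\|\cdot\|_*$, and that
$$
\|\zeta(t)\|_*\lesssim\gamma\eta^{2\sigma-1}\|v\|_{L^2}^2\,\Xi\Lambda^{3/2}
\le\gamma^{4.15}\,\Xi\Lambda^{3/2}.
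$$
On $\G$ this is $O(\gamma^{1.1})$, and its expectation on $\G$ is $O(\gamma^{3.1})$. By
continuity, on $\G$ the solution exists up to $\bar t$ and satisfies the stated bound.

Functions which are $O(\jb p^{1-\sigma})$ lie in $L^2(\jb p^\kappa dp)$, since
$\kappa<2\sigma-4$. So $\tilde\xi=\int L(a)Y_a^\flat(v(0))\,da$ is $O(\Xi)$ in $\X^*$, and on
$\G$ it differs from $\int_0^{\bar t}Y_\beta^\flat(v)\,dt$ by $O(\gamma\Xi^2)$ in $\X^*$. We set
$\xi=\un_\G\tilde\xi-\E(\un_\G\tilde\xi)$ and $Y^\flat=\int Y_a^\flat da$. By \eqref{m1} and
$\E(\Xi\un_{\G^c})\lesssim\gamma^{1.01}$, we have
$\E(\un_\G\tilde\xi)=Y^\flat(v(0))+O(\gamma)$. Taylor's formula for $F$ in the near region, and
\eqref{lens} outside, give in $\X^*$
\begin{equation}\label{tay}
Y^\flat(Q+w)=Y(Q)+Y'(Q)w+O(q(w)+\gamma),\qquad Y^\flat(Q+w)=Y^{(2)}(w)+O(\eta^3).
\end{equation}
This proves \eqref{inc}.

\emph{Step 3: the drift.} The estimates of Step 2 give, on $\G$ and in the norm $\|\cdot\|_*$,
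first $v(t)-v(0)=\gamma\int_0^tY_\beta(Q)\,dt'+O(\gamma^{1.1})$, and then
$$
v(\bar t)-v(0)=\gamma\tilde\xi+\gamma^2\iint_{0<t<t'<\bar t}
Y'_{\beta(t')}(Q)Y_{\beta(t)}(Q)\,dt\,dt'+\zeta+O(\gamma^{2.05}).
$$
Since $\Phi$ is $C^2$ on $\X$, its increment is
$$
\gamma\Phi'(v(0))\tilde\xi+\gamma^2\iint_{0<t<t'<\bar t}Y_{\beta(t)}Y_{\beta(t')}\Phi(Q)\,dt\,dt'
+O(\|\zeta\|_*)+o(\gamma^2)\,\Xi^2 .
$$
In the expectation of the first two terms, removing $\un_\G$ costs $o(\gamma^2)$. Write
$v(0)=g(Q+\tilde w)$ with $\tilde w\in\Z$. Then $g$ is at distance $O(\eta)$ from the identity
and $\|\tilde w\|_*\lesssim\eta$. The second estimate of \eqref{tay} holds equally around $gQ$.
By Lemma \ref{lP}, $\Phi'(v(0))Y^\flat(v(0))=O(\eta^3)=o(\gamma)$. Now \eqref{m1} and \eqref{m2}
give the two terms of \eqref{dPhi}.
\end{proof}

\section{Proof of Theorem \ref{t2}}

Let $\nu=\sigma\mu+4-\sigma$. We fix $\sigma$ so close to $4$ that the preceding results hold,
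that $B$ is small, and that
\begin{equation}\label{exp}
0<\mu<0.26\,\nu,\qquad\mu+\nu<\tfrac35,\qquad\mu+2\nu<1 .
\end{equation}
This is possible because $\nu=4\mu$ and $0<\mu<\frac1{10}$ for $\sigma=4$. We may assume
$T\le1$. We choose $\vep$ small and then the initial scale $N_0$ large. Constants in exponents,
as in $N^{C\vep}$, do not depend on $\vep$, and $o(1)$ refers to $N_0\to\infty$. For quantities
attached to an index $k$, the notation $a\lessapprox b$ means $a\le N_k^{C\vep}b$.

We define stopping times $t_k$, and $\F_{t_k}$-measurable group elements $g_k$ with parameters
$A_k,N_k,s_k,m_k$, such that $\beta(t_k)=s_k$. We start from $t_0=0$ and
$g_0=N_0^{(1-\mu)/2}D_{N_0}$, so that $u_0=g_0Q+\varphi$. Given $t_k$ and $g_k$, we set
\begin{gather*}
v(t_k)=g_k(Q+w_k),\qquad\gamma_k=m_k^\sigma N_k^{\sigma-4},\qquad\tau_k=\sum_{l<k}\gamma_l^2,\\
g_{k+1}=g_k\exp\big(\gamma_k(\Gamma_0+\lambda(w_k))\big).
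\end{gather*}
We go on as long as
\begin{gather}
\big|\log(N_k/N_0)-\dd_N\tau_k\big|+\big|\log(m_k/m_0)-\dd_m\tau_k\big|
\le\vep(\tau_k+\log N_0),\label{B1}\\
\|w_k\|_*\le\eta_k=\gamma_k^{0.49}.\label{B2}
\end{gather}
By \eqref{exp} these hold for $k=0$. Under \eqref{B1},
\begin{equation}\label{pow}
m_k=N_k^{-\mu+O(\vep)},\qquad\gamma_k=N_k^{-\nu+O(\vep)},\qquad A_k^2=N_k^{1-\mu+O(\vep)} .
\end{equation}
By \eqref{sym} and \eqref{exp}, the function $g_k^{-1}v(t_k+N_k^{-4}t)$ satisfies \eqref{step},
with $\gamma=\gamma_k$ and the Brownian motion $N_k^2(\beta(t_k+N_k^{-4}t)-s_k)$. We apply
Proposition \ref{pstep} conditionally on $\F_{t_k}$, with
\begin{equation}\label{hk}
h=N_k^2(s_{k+1}-s_k)=\gamma_k\big(1+O(\|w_k\|_\X)\big).
\end{equation}
This defines $t_{k+1}=t_k+N_k^{-4}\bar t$ and $\G_k,\xi_k,\zeta_k$. Note that the interval
$I_k=[s_k,s_{k+1}]$ is already known at time $t_k$.

Let $k_*$ be the first index $k$ such that $\G_{k-1}$, \eqref{B1} or \eqref{B2} fails. We shall
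prove that $k_*=\infty$ with probability $1-o(1)$.

\medskip
\emph{Step 1: the parameters.} By \eqref{B1}, $\gamma_k\le(N_0e^{\tau_k})^{-c}$ for some $c>0$.
So for every $r>2$ there is a deterministic bound $\sum_{k<k_*}\gamma_k^r=o(1)$. Also
$N_k^{-4}\le\gamma_k^6$. By Proposition \ref{pstep} and Markov's inequality, with probability
$1-o(1)$ all the events $\G_k$, $k<k_*$, occur and
\begin{equation}\label{E1}
\sum_{k<k_*}(t_{k+1}-t_k)\le T,\qquad\sum_{k<k_*}\gamma_k^{-1}\|\zeta_k\|_*\le1 .
\end{equation}

Let $\Phi^k$ be either $\log N_k+\Phi_N(Q+w_k)$ or $\log m_k+\Phi_m(Q+w_k)$, and let $\dd$ be the
corresponding drift. By \eqref{drift}, for $k\le k_*$,
$$
\sum_{l<k}\un_{\G_l}(\Phi^{l+1}-\Phi^l)=(\dd+o(1))\tau_k+M_k .
$$
Here $M$ is a martingale with increments $O(\gamma_l^{1-\vep})$ and conditional variances
$O(\gamma_l^2)$. Thus $\exp(\alpha M_k-C\alpha^2\tau_k)$ is a supermartingale for
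$|\alpha|\le1$. Taking $\alpha=\pm\vep/8C$, we find that with probability $1-o(1)$,
$|M_k|\le\frac\vep8(\tau_k+\log N_0)$ for all $k\le k_*$. Then \eqref{B1} holds also at
$k=k_*$. By Azuma's inequality and a union bound we have as well, with probability $1-o(1)$,
\begin{equation}\label{E2}
|\Phi^k-\Phi^l|\le N_l^{C\vep}\gamma_l(k-l)^{1/2}\qquad
\text{for }l<k\le k_*,\ k-l\le\gamma_l^{-2}.
\end{equation}

Define $n(s)$ by requiring that $\log n$ be affine on each $I_k$ and equal to
$\log N_k+\Phi_N(Q+w_k)$ at $s_k$. Then
\begin{equation}\label{nN}
|\log(n(s)/N_k)|\lesssim\|w_k\|_\X+\gamma_k^{1-\vep},\qquad s\in I_k .
\end{equation}
On the events above, $n$ is admissible on $[0,s_k]$ for every finite $k\le k_*$, with
$n_*=N_0^{1/2}$ and $\delta=C_1\vep$ for a large constant $C_1$. Indeed,
$|I_k|=N_k^{\nu-2+O(\vep)}(\tau_{k+1}-\tau_k)$, so \eqref{a1} follows from \eqref{B1}. For
$s\in I_l$, the clock $\tau$ increases by at most $1$ over the range of $s'$ in \eqref{a2}. In
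this range the steps have length $N_l^{-2-\nu+O(\vep)}$, so \eqref{a2} follows from \eqref{E2}.

Finally, with probability at least $1-e^{-2N_0}$, we have
$-\int_0^tV\,d\beta\le N_0+\int_0^tV^2dt'$ for all $t<T^*$. Lemma \ref{lK} then gives
$K(v(t_k))\le N_k^C$ for $k\le k_*$. Let $\bar N_k=N_k^{1+O(\vep)}$ be the least power of $2$
above $2\max_{[0,s_k]}n$, and let $\M_k$ be the operator $\M$ of Proposition \ref{pS} for
$\bar N=\bar N_k$. We fix $C_0$ so large that
\begin{equation}\label{high}
\|(1-\M_k)g_kw_k\|_*\lesssim\bar N_k^{-C_0/4}K(g_kw_k)^{1/2}\le1\le A_k\gamma_k .
\end{equation}

\medskip
\emph{Step 2: the equation of the radiation.} Let $z_k=\varphi+\sum_{l<k}g_l\zeta_l$. We have
$A_l\gamma_l=N_l^{(1-\mu-2\nu)/2+O(\vep)}$, and this exponent is positive. So \eqref{E1} gives
\begin{equation}\label{z}
\|z_k\|_*\lessapprox A_k\gamma_k .
\end{equation}
Put $w_k^\circ=w_k-g_k^{-1}z_k$ and $\tilde y_k=g_k(1+B)w_k^\circ$. Then $\tilde y_0=0$. By
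Proposition \ref{pQ}, $g_k^{-1}g_{k+1}Q=Q+\gamma_k(Y(Q)+\lambda(w_k)Q)+O(\gamma_k^2)$ in $\X^*$.
With \eqref{inc} and \eqref{z} this yields
$$
g_{k+1}w_{k+1}^\circ-g_kw_k^\circ=\gamma_kg_k(i\W w_k^\circ+\xi_k+e_k).
$$
Here and below, $e_k$ stands for any term such that
$\|e_k\|_{\X^*}\lessapprox\gamma_k+q(w_k)$. Since $B\in\mathfrak A$,
$$
g_{k+1}Bg_{k+1}^{-1}=g_k\big(B+\gamma_k[\Gamma_0,B]+O(\gamma_k\|w_k\|_\X+\gamma_k^2)\big)g_k^{-1}.
$$
By \eqref{bog}, $(1+B)i\W+[\Gamma_0,B]=i\V(1+B)$. Hence
$$
\tilde y_{k+1}-\tilde y_k=\gamma_kg_k\big(i\V g_k^{-1}\tilde y_k+(1+B)\xi_k+e_k\big).
$$
Let $\tilde y(s)$ be the affine interpolation of the $\tilde y_k$ at the points $s_k$, and let
$y(s)=U(s)\tilde y(s)$. As $\V$ is complex linear, the phase of $g_k$ drops out:
$N_k^2U(s_k)g_k\V g_k^{-1}U(-s_k)=\V_{N_k}$. Using $\V\in\mathfrak A$, \eqref{hk} and
\eqref{nN}, we see that $y$ solves \eqref{lin} with $f=f^1+f^2$, where on $I_k$
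\begin{equation}\label{f12}
f^1(s)=\frac{\gamma_k}{|I_k|}U(s)g_k(1+B)\xi_k,\qquad
\|f^2(s)\|_{\X^*_{n(s)}}\lessapprox A_k(\gamma_k+q(w_k)).
\end{equation}
We split $y=y^1+y^2$ and $\tilde y=\tilde y^1+\tilde y^2$ accordingly.

\medskip
\emph{Step 3: the response to the noise.} We claim that, outside a further event of probability
$o(1)$,
\begin{equation}\label{y1}
\|\M_k\tilde y_k^1\|_*\lessapprox A_k\gamma_k^{1/2}\qquad\text{for all finite }k\le k_* .
\end{equation}
The process $y^1$ is not a martingale transform, because the propagator depends on the future of
$n$. We therefore prove a bound which is uniform over admissible functions.

Fix a power of two $\bar N\ge n_*$. We first reduce to finitely many pairs $(\bar s,p)$. While
$n\le\bar N$, \eqref{smo} shows that $\partial_s\tilde y^1$ is $O(\bar N^C)$ in $L^2(ds;\X^*)$.
The Gaussian $U(-a)\M\delta_x$ is a $\bar N^C$-Lipschitz function of $p$ for the norm of $\X$,
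and its norm is $O(\bar N^C\jb p^{-c})$. So, up to an error at most $1$, it suffices to bound
$(\M\tilde y^1(\bar s))[p]$ for $(\bar s,p)$ in a deterministic set of cardinality $\bar N^C$.
We fix such a pair.

Let $\mathcal C$ be the set of admissible functions $n'\le\bar N$ on $[0,\bar s]$. For $r\le1$ it
has an $r$-net of cardinality at most $\exp(C\bar N^{2\delta}r^{-2})$, with $C$ depending on
$\delta$. To see this, encode $n'$ as follows. At the current point $s$, record the multiple
$\log\tilde n$ of $r$ nearest to $\log n'(s)$, and move to
$s+cr^2\tilde n^{\nu-2-\delta}$. By \eqref{a2} there are $O(1)$ choices at each move after the
first. By \eqref{a1} there are $O(2^{2\delta l}r^{-2})$ moves with
$\tilde n\in[2^l,2^{l+1}]$. Two functions with the same code are at distance $O(r)$.

Let $\mathcal C_j$ be such a net for $r=2^{-j}$, $0\le j\le C\log\bar N$. For
$n'\in\mathcal C$ let $\ell_{n'}(f)=(\M U(-\bar s)y_{n'}^f(\bar s))[p]$. Consider the
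deterministic linear forms $\ell=\ell_{n'}$ with $n'\in\mathcal C_0$, and
$\ell=\ell_{n'}-\ell_{n''}$ with $n'\in\mathcal C_j$ and $n''\in\mathcal C_{j-1}$ at distance at
most $2^{2-j}$. By \eqref{sup}, their norms with respect to $\|\cdot\|_{n'}$ satisfy
$\|\ell\|\lesssim2^{-j}\bar N^{1/5}\log\bar N$.

Let $\mathcal E_k\in\F_{t_k}$ be the event that $k<k_*$, $s_k<\bar s$ and
$|\log(n'/N_k)|\le2$ on $I_k\cap[0,\bar s]$. The variables
$\un_{\mathcal E_k}\ell(f^1\un_{I_k})$ are martingale increments. On $\mathcal E_k$, by
\eqref{f12}, \eqref{pow} and \eqref{exp},
$$
\|f^1\un_{I_k}\|_{n'}^2\lessapprox N_k^{8/5}A_k^2\gamma_kN_k^{-2}
\le\bar N^{3/5-\mu-\nu+C\vep}.
$$
The norms of the restrictions of $\ell$ to sources supported in $I_k$ are predictable, and their
squares add up to at most $\|\ell\|^2$. So the increments have predictable bounds whose squares
add up to at most $4^{-j}\bar N^{1-\mu-\nu+C\vep}$. By Azuma's inequality,
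$$
\P\Big(\Big|\sum_k\un_{\mathcal E_k}\ell(f^1\un_{I_k})\Big|
\ge\bar N^{(1-\mu-\nu+C\vep)/2+2\delta}\Big)\le4\exp(-c\,4^j\bar N^{4\delta}).
$$
The sum of these probabilities over all $\ell$, $j$, $(\bar s,p)$ and $\bar N$ is $o(1)$.

Now approximate the actual function $n$ by elements $n^j\in\mathcal C_j$. By \eqref{nN}, for each
$n^j$ the events $\mathcal E_k$ occur for all relevant $k$. We write $\ell_{n^j}(f^1)$, for the
largest $j$, as a telescopic sum of $O(\log\bar N)$ of the martingales above. By \eqref{sup} it
differs from $\ell_n(f^1)$ by at most $1$. Since
$A_k^2\gamma_k=\bar N_k^{1-\mu-\nu+O(\vep)}$, this proves \eqref{y1}.

\medskip
\emph{Step 4: conclusion.} We work on the intersection of the events above. Let $k\le k_*$ be
finite, and let $w_k^2=g_k^{-1}\M_k\tilde y_k^2$. We have
$$
w_k=w_k^2+g_k^{-1}\big(\M_k\tilde y_k^1+\M_kz_k+(1-\M_k)g_kw_k\big)-g_k^{-1}\M_kg_kBw_k^\circ .
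$$
By \eqref{y1}, \eqref{z} and \eqref{high}, the middle term is $\lessapprox\gamma_k^{1/2}$ in
$\|\cdot\|_*$. The operator $g_k^{-1}\M_kg_k$ is the heat flow at a time at most $1$. It is
bounded on $\X$ by an absolute constant. As in \eqref{psi}, its norm from $\X^*$ to
$\|\cdot\|_*$ is $O(\log N_k)$. Since $B$ is small, we first get
$\|w_k\|_\X\lessapprox\gamma_k^{1/2}+\|w_k^2\|_\X$, and then
\begin{equation}\label{key}
|w_k[p]|\lessapprox\gamma_k^{1/2}+\|w_k^2\|_\X+|w_k^2[p]| .
\end{equation}

For $k<k_*$ we also have $|w_k[p]|\le\eta_k$. Hence
$|w_k[p]|^2\lessapprox\gamma_k+\eta_k(\|w_k^2\|_\X+|w_k^2[p]|)$. In the near region,
$\eta_k\jb p^{(\kappa+1)/2-\sigma}\le\eta_k^{2(\sigma-\kappa)}\jb p^{-\kappa/2}$. Therefore
$$
q(w_k)\lessapprox\gamma_k+\eta_k^{2(\sigma-\kappa)}\|w_k^2\|_\X .
$$
By the equation on $I_k$, we have
$A_k\|w_k^2\|_\X\lesssim\|y^2(s)\|_{\X_{n(s)}}+A_k\gamma_k$ for all $s\in I_k$. Since
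$\sigma>\kappa$ and $\vep$ is small, \eqref{f12} becomes
$$
\|f^2(s)\|_{\X^*_{n(s)}}\le N_k^{C\vep}A_k\gamma_k+o(1)\|y^2(s)\|_{\X_{n(s)}},\qquad s\in I_k .
$$
The last term is absorbed by \eqref{smo}. On $[0,s_k]$, for any finite $k\le k_*$, we obtain
$$
\|f^2\|_n^2\lesssim\sum_{l<k}\gamma_l^2N_l^{3/5-\mu-\nu+C\vep}\lessapprox N_k^{3/5-\mu-\nu}.
$$
By \eqref{sup} and \eqref{pow}, $\|w_k^2\|_*\lessapprox\gamma_k^{1/2}$. Then \eqref{key} gives
$\|w_k\|_*\le N_k^{C\vep}\gamma_k^{1/2}$, which is less than $\gamma_k^{0.49}$ for small $\vep$.

If $k_*$ were finite, $\G_{k_*-1}$ would occur and both \eqref{B1} and \eqref{B2} would hold at
$k_*$, contrary to its definition. So $k_*=\infty$ with probability $1-o(1)$. In that case
$\tau_k\to\infty$, since otherwise $\gamma_k$ would be bounded from below by \eqref{B1}. Hence
$N_k\to\infty$ and $A_k\to\infty$. As $\beta(t_k)=s_k$,
$$
\|u(t_k)\|_{L^\infty}=A_k\|Q+w_k\|_{L^\infty}\longrightarrow\infty,
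$$
while $t_k\le T$ by \eqref{E1}. Thus $T^*(u_0)\le T$. The function $\varphi$ entered only through
a bound on its $H^1$ norm, so the convergence is uniform as stated. \qed

\end{document}
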